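\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newcommand{\lnew}{\lambda^{\mathrm{new}}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\dist}{\mathrm{dist}}

\title{A universal spectral gap for covers of hyperbolic surfaces in every degree $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
There is an absolute constant $c>0$ such that every hyperbolic surface of finite area has, in every degree $d\geq 3$, a connected cover with no new Laplace spectrum below $c$. Hatcher and Petri showed that this is false for $d=2$. We find the exact size of the failure: a surface of genus $g$ has a double cover with at most $g-2$ new eigenvalues below $c$ if it is closed, and at most $\max(g-1,0)$ if it has cusps, and both numbers are optimal. This answers a question of Hatcher and Petri.
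\end{abstract}

\textbf{Introduction.}
Throughout, $X=\Gamma\backslash\mathbb H$ is a connected, oriented, complete hyperbolic surface of finite area. It has {\it type} $(g,n)$ if it has genus $g$ and $n\geq 0$ cusps. Let $p:Y\to X$ be an unbranched cover of degree $d\geq 2$, not necessarily connected, with the lifted metric. A function on $Y$ is {\it new} if its sum over every fibre of $p$ is zero. The space $L^2(Y)$ is the orthogonal sum of the functions lifted from $X$ and the new functions, and the Laplacian preserves both summands. Its spectrum on the second is the {\it new spectrum} of $Y$.

\begin{definition}
For $j\geq 1$ put
$$\lnew_j(Y)=\inf_{E}\ \max_{0\neq u\in E}\frac{\int_Y|\nabla u|^2}{\int_Y u^2},$$
where $E$ runs over the $j$-dimensional spaces of smooth, compactly supported new functions.
\end{definition}
Thus $\lnew_1(Y)$ is the bottom of the new spectrum, and it vanishes when $Y$ is disconnected. The inequality $\lnew_{k+1}(Y)\geq c$ says that the new spectrum in $[0,c)$ consists of at most $k$ eigenvalues, counted with multiplicity. We prove

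\medskip
\textbf{Theorem 1} {\it There is an absolute constant $c>0$ such that every hyperbolic surface $X$ of finite area has, for every $d\geq 3$, a connected cover $Y$ of degree $d$ with $\lnew_1(Y)\geq c$.}
\medskip

The problem comes from graph theory. Bilu and Linial \cite{B-L} proposed to build expanders by taking repeated double covers with controlled new eigenvalues. Marcus, Spielman and Srivastava \cite{M-S-S} proved that every finite graph has a double cover with no new adjacency eigenvalue above the spectral radius of its universal cover. Hall, Puder and Sawin \cite{H-P-S} extended this to every degree. The corresponding statement for surfaces is that every $X$ has a double cover with $\lnew_1\geq 1/4$. It was asked by Sarnak, Hide and Magee and conjectured by Golubev and Kamber; see \cite{H-P} for this history. It was recently disproved in a strong form.

\medskip
\textbf{Theorem (Hatcher--Petri \cite[Theorem 1.1]{H-P}).} {\it Suppose that $g\geq 3$, or that $g=2$ and $n\geq 1$. For every $\epsilon>0$ there is a non-empty open set of surfaces of type $(g,n)$ all of whose double covers satisfy $\lnew_1<\epsilon$.}
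\medskip

In the positive direction, a random cover of a {\it fixed} surface satisfies $\lnew_1\geq 1/4-\epsilon$ with probability tending to $1$ as $d\to\infty$. This is due to Hide and Magee \cite{H-M} when $X$ has cusps. For closed $X$ it is due to Magee, Puder and van Handel \cite{M-P-vH}, after the bound $3/16-\epsilon$ of \cite{M-N-P}; see also \cite{H-M-T}. In these results the degree has to be large in terms of $X$. To our knowledge, no degree $d$ was known in which all surfaces have covers with a uniform gap. Theorem 1 shows that every degree other than $2$ has this property, with one constant for all degrees, all types and all metrics. It can therefore be iterated.

\medskip
\textbf{Corollary 1} {\it For every $X$ and every sequence of integers $d_j\geq 3$ there is a tower $X=X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots$ of connected covers, with $X_j\to X_{j-1}$ of degree $d_j$, such that all the $X_j$ have the same spectrum in $[0,c)$, with multiplicities.}
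\medskip

Here is an outline of the proof of Theorem 1. One cannot simply apply \cite{H-P-S} to a triangulation of $X$, because a cover of the $1$-skeleton usually does not extend over the faces. Instead we prescribe the cover on a part of $X$ that is large enough to control the Rayleigh quotient, but whose complement has enough topology for the cover to extend. This part consists of a graph and of small subsurfaces of Euler characteristic $-1$. The name we use for the latter follows Friedman \cite{F} and Monk and Thomas \cite{M-T}.

\begin{definition}
A {\it tangle} based at $x\in X$ is a compact connected subsurface $P\ni x$ together with a free basis $\alpha,\beta$ of $\pi_1(P,x)$, represented by loops of length at most $400$ which do not commute in $\pi_1(X,x)$. We require that $P$ is either a pair of pants with boundary curves $\alpha,\beta,\alpha\beta$, or a one-holed torus with boundary curve $\alpha\beta\alpha^{-1}\beta^{-1}$, up to free homotopy and orientation.
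\end{definition}
The boundary of a tangle need not be geodesic. Since $\alpha$ and $\beta$ do not commute, none of its boundary curves bounds a disc in $X$.

\begin{notation}
For a subsurface $\Sigma\subset X$ with compact boundary, $\widehat\Sigma$ is the closed surface obtained by capping the boundary circles with discs and filling in the cusps. Fix $o\in\mathbb H$. For a function $u$ on $Y$ and $y\in Y$, let $u_y$ be the pull-back of $u$ by a local isometry $\mathbb H\to Y$ sending $o$ to $y$. We write $\bar u(y)$ for the mean of $u_y$ over the ball $B(o,1)$.
\end{notation}
If $u$ is new then so is $\bar u$, because the lifts of a geodesic segment of $X$ end at the points of a fibre. All the geometry and analysis that we need is contained in the next statement.

\medskip
\textbf{Proposition 1} {\it There is an absolute constant $C$ with the following property. Every $X$ contains pairwise disjoint tangles $P_1,\dots,P_m$, based at points $x_1,\dots,x_m$, and a finite graph $H$ disjoint from them, such that:

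(a) for each component $\Sigma$ of $X\setminus\bigcup_i\mathrm{int}\,P_i$, the surface $\widehat\Sigma\setminus H$ is connected, and it has positive genus if $\widehat\Sigma$ does;

(b) for each $d\geq 2$ there is a cover $H_d\to H$ of degree $d$ such that, whenever a cover $p:Y\to X$ of degree $d$ extends $H_d$, every new $u\in C_c^\infty(Y)$ satisfies
\begin{equation}\label{main}
\int_Y u^2\leq C\int_Y|\nabla u|^2+C\sum_{i=1}^m\ \sum_{p(y)=x_i}\bar u(y)^2 .
\end{equation}
We allow $m=0$ and $H=\emptyset$.}
\medskip

The graph $H$ is extracted from a Delaunay graph by Rado's theorem on independent transversals, and $H_d$ comes from \cite{H-P-S}. The passage between $Y$ and a net in it is a discretization of the kind used by Brooks \cite{Br} and Kanai \cite{K}.

To remove the last term of (\ref{main}) we put an expander over each tangle. Let $K_d\subset S_d$ be the class of $d$-cycles if $d$ is odd, and the class of $(d-1)$-cycles if $d$ is even. It consists of even permutations.

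\medskip
\textbf{Lemma 1} {\it There is an absolute constant $\kappa>0$ such that for every $d\geq 3$ there are $a,b\in K_d$ with $ab\in K_d$ and
$$|v-av|^2+|v-bv|^2\geq\kappa|v|^2\qquad\text{for all } v\in\mathbb R^d \text{ with } \textstyle\sum_j v_j=0 .$$}

Property (a) and a theorem of Bertram on products of long cycles then extend the cover to all of $X$. This is carried out in \S 1.

In \S 2 we turn to double covers. Lemma 1 has no analogue for them, and a count in homology takes its place. Put
$$k(g,0)=g-2,\qquad k(g,n)=\max(g-1,0)\quad\text{for } n\geq 1 .$$

\textbf{Theorem 2} {\it There is an absolute constant $c>0$ such that every $X$ of type $(g,n)$ has a connected double cover $Y$ with $\lnew_{k+1}(Y)\geq c$, where $k=k(g,n)$. The index is optimal: if $k\geq 1$ and $\epsilon>0$, there is a surface of type $(g,n)$ all of whose double covers satisfy $\lnew_k<\epsilon$.}
\medskip

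This may be compared with the theorem of Otal and Rosas \cite{O-R}, by which $X$ itself has at most $2g-2+n$ eigenvalues in $[0,1/4]$. Our count does not grow with the number of cusps.

Hatcher and Petri ask \cite[Question 1.5]{H-P} whether their theorem quoted above extends to spheres with at least five cusps, to surfaces of genus $1$, or to closed surfaces of genus $2$. In all three cases $k(g,n)=0$, so the answer is no. Together, Theorems 1 and 2 decide every type and every degree.

\medskip
\textbf{Corollary 2} {\it Fix $(g,n)$ and $d\geq 2$. The number $\inf_X\max_Y\lnew_1(Y)$, taken over surfaces $X$ of type $(g,n)$ and covers $Y\to X$ of degree $d$, is positive if and only if $d\geq 3$, or $g\leq 1$, or $(g,n)=(2,0)$. When it is positive, it is bounded below by an absolute constant.}
\medskip

In \S 3 we observe that both lower bounds hold on closed surfaces of variable curvature at most $-1$.

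Our constant $c$ is effective but extremely small. It cannot exceed $1/4$: over a large embedded disc, place the first Dirichlet eigenfunction on two sheets with opposite signs. The method of this paper does not approach that value, and we do not decide the following.

\medskip
\textbf{Question.} {\it Do Theorems 1 and 2 hold with $c=1/4$?}
\medskip

For double covers of four-punctured spheres the answer is yes \cite[Theorem 1.2]{H-P}.

\section{Uniform lower bound on $\lnew_1$ in degree $d\geq 3$}
We first prove Proposition 1 and then deduce Theorem 1. The letter $C$ denotes absolute constants, which may change from line to line.

A set is {\it $s$-separated} if its distinct points are at distance at least $s$. A ball of radius $r$ in $\mathbb H$ contains a number of points of an $s$-separated set that is bounded in terms of $r$ and $s$. For $z\in\mathbb H$ put
$$\delta(z)=\min_{\gamma\in\Gamma\setminus\{1\}}\dist(z,\gamma z).$$
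This descends to a $2$-Lipschitz function on $X$, twice the injectivity radius. We call a point {\it thick} if $\delta\geq 1/2$ there. The thick points form a compact subset of $X$. We call $z$, and its image in $X$, {\it tangled} if two non-commuting elements of $\Gamma$ both move $z$ by at most $100$.

\medskip
\textbf{Proof of Proposition 1.} We start with the local geometry at tangled and at untangled points.

\begin{lemma}\label{tangle}
Every tangled point $x\in X$ is the base point of a tangle contained in $B(x,51)$.
\end{lemma}
\textbf{Proof.} There are two non-commuting geodesic loops at $x$ of length at most $100$. Their union is a finite connected graph of total length at most $200$, lying within distance $50$ of $x$. Take $x$ as a vertex and choose a spanning tree. Each remaining edge defines a loop at $x$ of length at most $400$. These loops generate a non-abelian subgroup of $\pi_1(X,x)$, so two of them, $\alpha$ and $\beta$, do not commute.

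Let $P$ be a thin regular neighborhood of the union of the tree and the two corresponding edges. It is an oriented disc with two bands. If the ends of the bands alternate around the disc, $P$ is a one-holed torus whose boundary is the commutator. Otherwise $P$ is a pair of pants with boundary curves $\alpha,\beta,\alpha\beta^{\pm1}$, and we invert $\beta$ if necessary. $\Box$

\begin{lemma}\label{escape}
Let $z\in\mathbb H$ be untangled.

(i) If $\delta(z)\geq 40$, there is a half-circle of directions at $z$ whose unit speed rays $\sigma$ satisfy $\delta(\sigma(10))\geq 40$.

(ii) If $z$ is thick, there is a point $z'$ with $\dist(z,z')=25$ and $\delta(z')\geq 40$.
\end{lemma}
\textbf{Proof.} Let $\Gamma_z$ be the set of $\gamma\neq1$ that move $z$ by at most $100$. Any other non-trivial element moves each point within distance $25$ of $z$ by more than $50$. So only $\Gamma_z$ matters, and we may assume that it is non-empty.

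The elements of $\Gamma_z$ commute. Hence they are hyperbolic with a common axis, or parabolic with a common fixed point, which we place at $\infty$. For $\gamma\in\Gamma_z$ and $w\in\mathbb H$,
$$\sinh\tfrac12\dist(w,\gamma w)=c_\gamma f(w),$$
where $c_\gamma>0$ and $f(w)$ is the hyperbolic cosine of the distance to the axis, respectively $1/\mathrm{Im}\,w$. In both cases $f$ is smooth and convex along geodesics. So it is non-decreasing along each ray with $df(\sigma'(0))\geq 0$, which gives (i).

For (ii), follow the ray that moves orthogonally away from the axis, respectively vertically downwards. Along it $f(\sigma(t))\geq f(z)\cosh t$. It remains to note that $\sinh(1/4)\cosh 25\geq\sinh 20$. $\Box$

\medskip
Choose a maximal $200$-separated set $\{x_1,\dots,x_m\}$ of thick tangled points of $X$. The tangles $P_i\subset B(x_i,51)$ given by Lemma \ref{tangle} are pairwise disjoint. Choose also a maximal $10$-separated subset $N$ of $\{\delta\geq 40\}\subset X$. Its preimage $\widetilde N\subset\mathbb H$ is $10$-separated. By maximality and Lemma \ref{escape}(ii),
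\begin{equation}\label{dense}
\text{every thick point is at distance less than $200$ from } N\cup\{x_1,\dots,x_m\}.
\end{equation}
Call $v\in N$ {\it free} if $\dist(v,x_i)\geq 200$ for all $i$. By maximality of $\{x_i\}$, free points are untangled.

\begin{lemma}\label{delaunay}
There is a graph $G$ embedded in $X$, with vertex set $N$ and without loops or multiple edges, such that every edge has length less than $20$ and every free vertex has degree at least $66$.
\end{lemma}
\textbf{Proof.} Join distinct $v,w\in N$ if there is a point $q\in X$ with $\dist(q,v)=\dist(q,w)<10$ and with all other points of $N$ strictly farther from $q$. For each such pair choose one $q$, and draw the edge as the union of the shortest segments $[v,q]$ and $[q,w]$.

By the triangle inequality and its equality case, every point of $[v,q)$ has $v$ as its unique nearest point in $N$. So half-edges issuing from different vertices meet only at the midpoint of a common edge. Two half-edges issuing from $v$ lie in the embedded ball $B(v,10)$. Neither contains the other, since an endpoint $q$ has exactly two nearest points in $N$. Thus $G$ is embedded.

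Let $v$ be free, with lift $\tilde v$, and let $\sigma$ be a ray from $\tilde v$ as in Lemma \ref{escape}(i). By maximality of $N$, the point $\sigma(10)$ is at distance less than $10$ from $\widetilde N$. So there is a first time $t<10$ at which $\sigma$ meets the bisector of $\tilde v$ and some other point $\tilde w\in\widetilde N$. Then $\dist(\tilde v,\tilde w)<20$, so only finitely many $\tilde w$ occur. Two different bisectors meet in at most one point. Hence $\tilde w$ is unique for all but finitely many $\sigma$.

As $\delta\geq 40$ on $\widetilde N$, the points of $\widetilde N\cap B(\tilde v,20)$ have distinct images in $X$. So the points $\tilde w$ that occur for these generic rays give distinct neighbors of $v$. Each bisector is at distance at least $5$ from $\tilde v$, and is therefore seen from $\tilde v$ under an angle at most $2\arctan(1/\sinh 5)$. The rays $\sigma$ fill an angle $\pi$. So the degree of $v$ is at least $\frac\pi2\sinh 5>66$. $\Box$

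\medskip
The degrees of $G$ are bounded by an absolute constant, because $\widetilde N$ is $10$-separated. We now thin out $G$ so that it no longer separates. The tool is the following.

\medskip
\textbf{Theorem (Rado \cite{R}).} {\it Let $(A_j)_{j\in J}$ be a finite family of subsets of a finite vector space, and let $k\geq 0$. Suppose that for each $I\subset J$ the span of $\bigcup_{j\in I}A_j$ has dimension at least $|I|-k$. Then one can choose $a_j\in A_j$, for all but at most $k$ indices $j$, so that the chosen vectors are linearly independent.}
\medskip

The usual statement is the case $k=0$. The general case follows from it by adding the same $k$ new independent vectors to every $A_j$.

\begin{lemma}\label{nonsep}
Let $G$ be a finite graph without loops or multiple edges, embedded in a closed connected oriented surface $S$. Let $F$ be a set of vertices of degree at least $66$. Then $G$ has a subgraph $H$ in which every vertex of $F$ has degree at least $9$, such that $S\setminus H$ is connected, and has positive genus if $S$ does.
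\end{lemma}
\textbf{Proof.} Regard the edges as vectors in $C_1(G;\F)/Z$, where $Z$ is the space of cycles of $G$ that are null-homologous in $S$. Let $E$ be a set of edges whose complement in $S$ has $r$ components. The elements of $Z$ supported in $E$ are spanned by the mod $2$ boundaries of these components, and the only relation among the boundaries is that their sum is zero. So $E$ has rank $|E|-r+1$. In particular $E$ is independent exactly when its complement is connected.

If $r\geq 2$, each of the $r$ boundaries is a non-zero cycle and so has at least three edges. An edge occurs in at most two of them, so $3r\leq 2|E|$. In every case the rank of $E$ is at least $|E|/3$.

For $F'\subset F$ there are at least $33|F'|$ edges with an endpoint in $F'$, and they have rank at least $11|F'|$. Apply Rado's theorem with $k=0$ to the family that contains, for each $v\in F$, eleven copies of the set of edges at $v$. We obtain a subgraph $H$ with connected complement in which every vertex of $F$ has degree at least $11$.

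It remains to obtain the condition on the genus by deleting at most two edges. Let $U$ be a regular neighborhood of $H$, made of discs and bands, and let $M$ be the closure of $S\setminus U$. Deleting an edge attaches a band to $M$, so $M$ stays connected. There are three cases.

If $H$ is a forest, then $M$ has the same genus as $S$.

Suppose that some component of $U$ has at least two boundary circles. Then some band has its two sides on different circles. Indeed, otherwise consecutive corners at each vertex would lie on the same circle, and the component, being connected, would have only one. Deleting the corresponding edge joins two different boundary circles of the connected surface $M$ by a band. This raises the genus of $M$ by one.

Finally, suppose that $H$ contains a cycle and that each component of $U$ has one boundary circle. Delete an edge of a cycle. The component that contained it stays connected, and its Euler characteristic changes by one. Its number of boundary circles is now even, and we are in the previous case. $\Box$

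\medskip
Discard from the graph of Lemma \ref{delaunay} the edges with no free endpoint, and then the isolated vertices. What remains lies within distance $20$ of the free vertices, so it misses all the $P_i$. For each component $\Sigma$ of $X\setminus\bigcup_i\mathrm{int}\,P_i$, apply Lemma \ref{nonsep} in $\widehat\Sigma$ to the part of the graph that lies in $\Sigma$, with $F$ the set of its free vertices. Let $H$ be the union of the resulting graphs. Then (a) holds, and every free point of $N$ has degree at least $9$ in $H$.

To define $H_d$ we use the following result. As for surfaces, a function on the vertices of a covering graph is {\it new} if its fibre sums vanish.

\medskip
\textbf{Theorem (Hall--Puder--Sawin \cite{H-P-S}; \cite{M-S-S} for $d=2$).} {\it For every $d\geq 2$, every finite connected graph without loops has a cover of degree $d$ whose adjacency operator, restricted to new functions, has no eigenvalue larger than the spectral radius of the universal covering tree.}
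\medskip

Form an abstract graph $H^*$ with the same edges as $H$ by splitting vertices. Split each free vertex into vertices of degrees between $9$ and $17$. Split each other vertex into vertices of degree $1$. A tree with degrees at most $17$ has spectral radius at most $2\sqrt{16}=8$. Applying the theorem to each component, we get a cover of $H^*$ of degree $d$ whose adjacency operator $A$ satisfies $\langle Af,f\rangle\leq 8|f|^2$ for new $f$. On this cover, for new $f$,
$$\sum_{\text{edges }yy'}(f(y)-f(y'))^2=\sum_y\deg(y)f(y)^2-\langle Af,f\rangle\geq\sum_y(\deg(y)-8)f(y)^2 .$$
Now identify, by arbitrary bijections, the fibres over vertices of $H^*$ that come from the same vertex of $H$. Put $d$ points over each isolated vertex of $H$. This defines $H_d\to H$. A new function $f$ on $H_d$ pulls back to a new function on the cover of $H^*$. Since the degrees of $H$ are bounded, we obtain
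\begin{equation}\label{graph}
\sum_{p(y)\text{ free}}f(y)^2\leq\sum_{\text{edges }yy'}(f(y)-f(y'))^2+C\sum_{p(y)\text{ not free}}f(y)^2 .
\end{equation}

Let $p:Y\to X$ extend $H_d$, and let $u\in C_c^\infty(Y)$ be new. Write $Y_0$ for the preimage of the set of thick points, and put
$$\mathcal E=\int_Y|\nabla u|^2,\qquad \mathcal T=\sum_{i=1}^m\sum_{p(y)=x_i}\bar u(y)^2 .$$
The thin part is handled by the classical fact that collars and cusps have Dirichlet spectrum in $[1/4,\infty)$.

\begin{lemma}\label{thin}
We have $\int_Yu^2\leq 8\,\mathcal E+129\int_{Y_0}u^2$.
\end{lemma}
\textbf{Proof.} The set $\{\delta\leq 1\}\subset X$ is contained in a disjoint union of open collars and cusps \cite[Chapter 4]{Bu}. These carry a vector field $W$ with $|W|\leq 1$ and $\mathrm{div}\,W=1$. In a collar take $W=\tanh r\,\partial_r$, with $r$ the signed distance to the core. In a cusp take the unit field pointing away from the puncture. Lift $W$ and $\delta$ to $Y$.

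Let $\varphi=\min(1,\max(0,2-2\delta))$ and $w=\varphi u$. Integration by parts gives $\int w^2=-2\int w\langle W,\nabla w\rangle$, hence $\int w^2\leq 4\int|\nabla w|^2$. Since $|\nabla\varphi|\leq 4$, and $\varphi=1$ outside $Y_0$,
$$\int_{Y\setminus Y_0}u^2\leq\int_Yw^2\leq 8\,\mathcal E+128\int_{Y_0}u^2 .\qquad\Box$$

For $y\in Y$ put $e(y)=\int_{B(o,2000)}|\nabla u_y|^2$. The Poincar\'e inequality on this fixed ball of $\mathbb H$ gives $\int_{B(o,2000)}(u_y-\bar u(y))^2\leq Ce(y)$. Consequently
\begin{equation}\label{poinc}
(\bar u(y)-\bar u(y'))^2\leq Ce(y)\qquad\text{if }\dist(y,y')\leq 1200,
\end{equation}
\begin{equation}\label{ball}
\int_{B(y,200)}u^2\leq C\big(\bar u(y)^2+e(y)\big).
\end{equation}
The preimages in $\mathbb H$ of $N$ and of $\{x_1,\dots,x_m\}$ are each $1/2$-separated. So a ball of radius $2000$ contains a bounded number of their points, and unfolding the integrals gives
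\begin{equation}\label{overlap}
\sum_{p(y)\in N}e(y)+\sum_{i=1}^m\sum_{p(y)=x_i}e(y)\leq C\mathcal E .
\end{equation}

A point $v\in N$ that is not free is joined to some $x_i$ by a path of length less than $200$. The lifts of this path match the two fibres, and each $x_i$ arises from a bounded number of points $v$. By (\ref{poinc}) and (\ref{overlap}),
$$\sum_{p(y)\in N\text{ not free}}\bar u(y)^2\leq C(\mathcal E+\mathcal T).$$
Now apply (\ref{graph}) to $f=\bar u$. The edges have length less than $20$ and the degrees are bounded. So the sum over the edges is at most $C\mathcal E$, again by (\ref{poinc}) and (\ref{overlap}). Hence
$$\sum_{p(y)\in N}\bar u(y)^2\leq C(\mathcal E+\mathcal T).$$
By (\ref{dense}), the balls of radius $200$ around the points lying over $N\cup\{x_1,\dots,x_m\}$ cover $Y_0$. Thus (\ref{ball}) and (\ref{overlap}) give $\int_{Y_0}u^2\leq C(\mathcal E+\mathcal T)$. Lemma \ref{thin} now yields (\ref{main}), and Proposition 1 is proved. $\Box$

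\begin{remark}\label{trivial}
If $H_2$ is the trivial cover, then (\ref{main}) holds for every double cover of $X$. Indeed, the new eigenvalues of the trivial double cover of $H^*$ are the eigenvalues of $H^*$, so the largest of these is at most $8$. Every finite cover of $H^*$ has the same largest eigenvalue as $H^*$. So (\ref{graph}) holds for every double cover of $H$.
\end{remark}

\subsection{Proof of Theorem 1}
We begin with the permutations that will be placed over the tangles. Products are composed from right to left.

\medskip
\textbf{Proof of Lemma 1.} For $B\subset\{1,\dots,d\}$ put $\partial(B)=|aB\setminus B|+|bB\setminus B|$. This is the number of edges leaving $B$ in the $4$-regular Schreier graph of $(a,b)$, and it is the same for $B$ and its complement. By the discrete Cheeger inequality \cite{D}, it suffices to find $a,b\in K_d$ with $ab\in K_d$ and
\begin{equation}\label{expand}
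\partial(B)\geq|B|/1000\qquad\text{whenever }|B|\leq d/2 .
\end{equation}

Suppose first that $d$ is odd. We use a union bound in the manner of Pinsker \cite{P}. Let $a=(1\,2\,\dots\,d)$ and let $b$ be uniformly random in $S_d$. For odd $d$, a given $d$-cycle has exactly $2(d-1)!/(d+1)$ factorizations into two $d$-cycles (Boccara \cite{Bo}; see also \cite{St}). Applying this to $a=(ab)b^{-1}$, we see that $b$ and $ab$ are both $d$-cycles with probability $2/(d(d+1))$.

Put $\eta=1/100$. Call a set $B$ of size $s$, with $1\leq s\leq d/2$, {\it bad} if $\partial(B)\leq\eta s$. Since $|aB\setminus B|\geq 1$, a bad set has $s\geq 100$. It is a union of at most $\eta s$ intervals of the cycle $a$, so it is determined, up to complement, by at most $2\eta s$ of the $d$ gaps between consecutive points. We use the estimate $\sum_{j\leq t}\binom dj\leq(ed/t)^t$, valid for $0<t\leq d$. It shows that there are at most $2(ed/2\eta s)^{2\eta s}$ candidates of size $s$.

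If a candidate $B$ is bad, then $b$ maps all but at most $\eta s$ of its points into $B$. This has probability at most $(e/\eta)^{\eta s}(s/d)^{(1-\eta)s}$. So there is a bad set of size $s$ with probability at most
$$2\Big((e/\eta)^{3\eta}(s/d)^{1-3\eta}\Big)^s\leq 2(s/d)^{s/2},$$
because $(100e)^{0.03}\,2^{-0.47}<1$. Moreover
$$\sum_{100\leq s\leq d/2}2(s/d)^{s/2}\leq\frac{16}{d^3}\sum_{s\geq 100}s^32^{-s/2}<\frac1{d^3}<\frac{2}{d(d+1)} .$$
Hence for some $b$ both $b$ and $ab$ are $d$-cycles and there is no bad set. This gives (\ref{expand}) with $100$ in place of $1000$.

Now let $d\geq 4$ be even. On the set $\{1,5,6,\dots,d\}$, which has $d-3$ elements, take the pair $a_1,b_1$ just constructed, or the identity if $d=4$. Let $a_2=(1\,2\,3)$ and $b_2=(1\,3\,4)$, so that $b_2a_2=(1\,2\,4)$. Put
$$a=a_2a_1,\qquad b=b_1b_2 .$$
The product of an $l$-cycle and an $l'$-cycle that share exactly one point is an $(l+l'-1)$-cycle. So $a$ and $b$ are $(d-1)$-cycles. So is $ab$, which is conjugate to $(a_1b_1)(b_2a_2)$.

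The fixed point of $a$ is $4$ and that of $b$ is $2$, so the pair acts transitively. Also $a$ and $b$ differ from $a_1$ and $b_1$ at three points each. For $1\leq|B|\leq d/2$, both $B$ and its complement contain at least $|B|-3$ points of $\{1,5,\dots,d\}$. Therefore
$$\partial(B)\geq\max\Big(1,\ \frac{|B|-3}{100}-6\Big)\geq\frac{|B|}{1000}.\qquad\Box$$

To extend covers we argue as in the realization problem for branched covers \cite{E-K-S}, starting from the following fact.

\medskip
\textbf{Theorem (Bertram \cite{Be}).} {\it If $d\geq 3$ and $3d/4\leq l\leq d$, then every even permutation in $S_d$ is a product of two $l$-cycles.}
\medskip

So every even permutation is a product $\tau\tau'$ with $\tau,\tau'\in K_d$. It is then also a commutator in $S_d$, because $\tau'$ is conjugate to $\tau^{-1}$. Recall that a cover of a circle is determined up to isomorphism by the cycle type of its monodromy.

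\medskip
\textbf{Lemma 2} {\it Let $d\geq 3$ and let $M$ be a compact connected oriented surface. Prescribe a cover of degree $d$ on each boundary circle, so that the product of the signs of the monodromies is $1$. Suppose that $M$ has positive genus, or that at least two of the monodromies lie in $K_d$. Then the cover extends to $M$.}

\medskip
\textbf{Proof.} Let $h$ be the genus of $M$ and $r$ its number of boundary circles. We must solve
$$[A_1,B_1]\cdots[A_h,B_h]\,\tau_1\cdots\tau_r=1$$
in $S_d$, with each $\tau_j$ in a prescribed conjugacy class. If $h\geq 1$, choose the $\tau_j$ arbitrarily in their classes. Write the even permutation $(\tau_1\cdots\tau_r)^{-1}$ as $[A_1,B_1]$, and take the other $A_j,B_j$ to be trivial. If $h=0$, number the circles so that the first two classes are $K_d$, and choose $\tau_3,\dots,\tau_r$ arbitrarily. Then $(\tau_3\cdots\tau_r)^{-1}$ is even, and Bertram's theorem provides $\tau_1$ and $\tau_2$. $\Box$

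\subsubsection*{End of the proof of Theorem 1.}
Take $P_i$, $x_i$, $H$ and $H_d$ from Proposition 1, and $a,b$ from Lemma 1. Let $\alpha,\beta$ be the basis of the tangle $P_i$. We define a cover of $P_i$ by its monodromy.

If $P_i$ is a pair of pants, send $\alpha$ to $a$ and $\beta$ to $b$. If $P_i$ is a one-holed torus, send $\alpha$ to $a$, and send $\beta$ to a permutation $t$ with $ta^{-1}t^{-1}=b$. The boundary then has monodromy $ab$. In both cases all boundary monodromies lie in $K_d$, and there are two loops at $x_i$, of length at most $1200$, with monodromies $a$ and $b$.

Let $U$ be a regular neighborhood of $H$ disjoint from the tangles. The cover $H_d$ extends to $U$. Let $\Sigma$ be a component of $X\setminus\bigcup_i\mathrm{int}\,P_i$, and let $M$ be the closure of $\Sigma\setminus U$. By (a), $M$ is connected. We claim that the cover given on $\partial M$ extends to $M$.

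If $\Sigma$ has a cusp this is clear, since the monodromy around the cusp is not prescribed and can be used to satisfy the relation in $\pi_1(M)$.

Suppose that $\Sigma$ is compact. The monodromies on $\partial\Sigma$ lie in $K_d$ and are even. The signs on $\partial U\cap\Sigma$ have product $1$, because the cover is defined on the compact surface $U\cap\Sigma$. If $\Sigma$ has at least two boundary circles, Lemma 2 applies. Otherwise $\Sigma$ has positive genus, since it is neither a sphere nor a disc. Then $M$ has positive genus by (a), and Lemma 2 applies again.

We have built a cover $p:Y\to X$ of degree $d$ that extends $H_d$. Let $u\in C_c^\infty(Y)$ be new. The vector $(\bar u(y))_{p(y)=x_i}$ has sum zero, and each $y$ in this fibre is within distance $1200$ of $ay$ and of $by$. By Lemma 1 and (\ref{poinc}),
$$\kappa\sum_{p(y)=x_i}\bar u(y)^2\leq\sum_{p(y)=x_i}\Big((\bar u(y)-\bar u(ay))^2+(\bar u(y)-\bar u(by))^2\Big)\leq C\sum_{p(y)=x_i}e(y).$$
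Sum over $i$ and use (\ref{overlap}). Then (\ref{main}) becomes $\int_Yu^2\leq C\int_Y|\nabla u|^2$ with an absolute constant $C$. Thus $\lnew_1(Y)\geq 1/C$, and in particular $Y$ is connected. $\Box$

\medskip
The surface $Y$ is again connected and of finite area, and its spectrum in $[0,c)$ is that of $X$. Corollary 1 follows by induction.

\section{Genus and double covers.}
In this section we prove Theorem 2. Homology is taken with coefficients in $\F$, so that double covers of $X$ correspond to linear forms on $H_1(X)$. We keep the tangles $P_i$ and the graph $H$ of Proposition 1, and we write $W_i$ for the image of $H_1(P_i)$ in $H_1(X)$. Put $k=k(g,n)$.

We want a linear form that induces $H_2$ on $H$ and is non-zero on as many of the $W_i$ as possible. The first lemma shows that these two requirements do not interfere.

\begin{lemma}\label{indep}
The natural map $H_1(H)\to H_1(X)/\sum_iW_i$ is injective.
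\end{lemma}
\textbf{Proof.} Let $z$ be a cycle in the kernel. Let $z_\Sigma$ be its part in a component $\Sigma$ of $X\setminus\bigcup_i\mathrm{int}\,P_i$, and let $D$ be the union of the capping discs in $\widehat\Sigma$. By excision there is a homomorphism
$$H_1(X)\to H_1(X,X\setminus\mathrm{int}\,\Sigma)\cong H_1(\Sigma,\partial\Sigma)\to H_1(\widehat\Sigma,D).$$
It kills every $W_i$ and sends $z$ to the class of $z_\Sigma$. The map $H_1(\widehat\Sigma)\to H_1(\widehat\Sigma,D)$ is injective, so $z_\Sigma$ is null-homologous in $\widehat\Sigma$. Since $\widehat\Sigma\setminus H$ is connected, $z_\Sigma=0$. $\Box$

\begin{lemma}\label{rank}
For every $I\subset\{1,\dots,m\}$ we have $\dim\sum_{i\in I}W_i\geq|I|-k$.
\end{lemma}
\textbf{Proof.} We may assume that $I$ is non-empty. Put $P=\bigcup_{i\in I}P_i$. Suppose that $X\setminus\mathrm{int}\,P$ has $r_0$ compact components and $r_1$ non-compact ones. Then $\dim H_2(X,P)=r_0$ and $\dim H_1(P)=2|I|$. The exact sequence
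$$0\to H_2(X)\to H_2(X,P)\to H_1(P)\to H_1(X)$$
gives
$$\dim\sum_{i\in I}W_i=2|I|-r_0+\dim H_2(X).$$

For a component $Q$ of $X\setminus\mathrm{int}\,P$, let $g_Q$ be its genus and $b_Q\geq 1$ its number of boundary circles. If $Q$ is compact it is not a disc, so $g_Q+b_Q\geq 2$. The graph dual to the decomposition of $X$ along $\partial P$ is connected, with $|I|+r_0+r_1$ vertices and $\sum_Qb_Q$ edges. The genus of $X$ is the first Betti number of this graph plus the sum of the genera of the pieces. Hence
$$g\geq\sum_Q(g_Q+b_Q)-|I|-r_0-r_1+1\geq r_0-|I|+1 .$$
It follows that $\dim\sum_{i\in I}W_i\geq|I|-(g-1)+\dim H_2(X)$. Finally, $\dim H_2(X)$ is $1$ if $n=0$, and is $0$ otherwise. $\Box$

\medskip
\textbf{Proof of Theorem 2.} By Lemma \ref{rank} and Rado's theorem, there are a set $J\subset\{1,\dots,m\}$ with $|J|\leq k$ and linearly independent classes $w_i\in W_i$ for $i\notin J$. By Lemma \ref{indep} there is a linear form $\chi$ on $H_1(X)$ that induces the cover $H_2$ on $H$ and satisfies $\chi(w_i)=1$ for all $i\notin J$.

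If $\chi=0$, then every index lies in $J$ and $H_2$ is trivial. In that case we replace $\chi$ by any non-zero form; Remark \ref{trivial} shows that (\ref{main}) remains valid. So $\chi$ defines a connected double cover $Y$ on which (\ref{main}) holds.

Let $u\in C_c^\infty(Y)$ be new, let $i\notin J$, and let $y,y'$ be the two points over $x_i$. One of the two basis loops of $P_i$ lifts to a path from $y$ to $y'$. Since $\bar u(y')=-\bar u(y)$, inequality (\ref{poinc}) gives $4\bar u(y)^2\leq Ce(y)$. By (\ref{overlap}) and (\ref{main}),
$$\int_Yu^2\leq C\int_Y|\nabla u|^2+C\sum_{i\in J}\sum_{p(y)=x_i}\bar u(y)^2 .$$
The last term vanishes on a subspace of codimension at most $k$ in the new functions. Every space of dimension $k+1$ contains a non-zero element of this subspace. So $\lnew_{k+1}(Y)\geq 1/C$.

For optimality we use the construction of \cite{H-P}, with $k$ pairs of pants in place of one. Assume that $k\geq 1$. If $n=0$, take a sphere with $g$ holes and attach a one-holed torus to each hole. If $n\geq 1$, take a sphere with $g+1$ holes and attach one-holed tori to $g$ of them. Make the last hole a cusp if $n=1$, and attach to it a disc with $n$ punctures if $n\geq 2$.

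In each case the holed sphere has $k+2$ holes, so it is a union of $k$ pairs of pants. Its homology maps to zero in $H_1(X)$, because it is generated by the boundaries of the tori. So every double cover is trivial over each of the $k$ pairs of pants.

Choose the hyperbolic metric so that their boundary geodesics have length $\ell$. On each of them take the function $\min(1,\text{distance to the boundary})$. Lift it with opposite signs to the two sheets, and extend it by zero. This gives $k$ new functions in $H^1(Y)$ whose supports have disjoint interiors. Each has energy $O(\ell)$ and squared norm $4\pi-O(\ell)$. Compactly supported smooth new functions are dense among the new functions of $H^1(Y)$. Hence $\lnew_k(Y)=O(\ell)$ for every double cover $Y$, and we let $\ell\to 0$. $\Box$

\medskip
We have $k(g,n)=0$ exactly when $g\leq 1$ or $(g,n)=(2,0)$. So Corollary 2 follows from Theorems 1 and 2.

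\section{Closed surfaces of variable negative curvature.}
The definition of $\lnew_j$ makes sense for any Riemannian metric. Because our constants do not depend on the hyperbolic structure, the two lower bounds pass to variable curvature without loss and without a lower curvature bound.

\medskip
\textbf{Corollary 3} {\it Let $X$ be a closed connected oriented Riemannian surface of genus $g$ with curvature $K\leq-1$. Then $X$ has, for every $d\geq 3$, a connected cover of degree $d$ with $\lnew_1\geq c$. It also has a connected double cover with $\lnew_{g-1}\geq c$. Here $c$ is the smaller of the constants in Theorems 1 and 2.}

\medskip
\textbf{Proof.} By uniformization the metric is $e^{2\psi}h$ with $h$ hyperbolic. Then $Ke^{2\psi}=-1-\mathrm{div}_h\nabla_h\psi$. At a maximum of $\psi$ this gives $-e^{2\psi}\geq Ke^{2\psi}\geq-1$. So $\psi\leq 0$ everywhere, which is the Schwarz lemma of Ahlfors \cite{A}. The space of new functions on a cover does not depend on the metric, and the Dirichlet integral is conformally invariant. So every Rayleigh quotient for $e^{2\psi}h$ is at least the corresponding quotient for $h$. Now apply Theorems 1 and 2 to $h$. $\Box$

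\begin{thebibliography}{M-P-vH}

\bibitem[A]{A} Ahlfors, L. V.; An extension of Schwarz's lemma. Trans. Amer. Math. Soc. 43 (1938), 359--364.

\bibitem[Be]{Be} Bertram, E.; Even permutations as a product of two conjugate cycles. J. Combin. Theory Ser. A 12 (1972), 368--380.

\bibitem[B-L]{B-L} Bilu, Y.; Linial, N.; Lifts, discrepancy and nearly optimal spectral gap. Combinatorica 26 (2006), 495--519.

\bibitem[Bo]{Bo} Boccara, G.; Nombre de repr\'esentations d'une permutation comme produit de deux cycles de longueurs donn\'ees. Discrete Math. 29 (1980), 105--134.

\bibitem[Br]{Br} Brooks, R.; The spectral geometry of a tower of coverings. J. Differential Geom. 23 (1986), 97--107.

\bibitem[Bu]{Bu} Buser, P.; Geometry and spectra of compact Riemann surfaces. Progr. Math. 106, Birkh\"auser, 1992.

\bibitem[D]{D} Dodziuk, J.; Difference equations, isoperimetric inequality and transience of certain random walks. Trans. Amer. Math. Soc. 284 (1984), 787--794.

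\bibitem[E-K-S]{E-K-S} Edmonds, A. L.; Kulkarni, R. S.; Stong, R. E.; Realizability of branched coverings of surfaces. Trans. Amer. Math. Soc. 282 (1984), 773--790.

\bibitem[F]{F} Friedman, J.; A proof of Alon's second eigenvalue conjecture and related problems. Mem. Amer. Math. Soc. 195 (2008), no. 910.

\bibitem[H-P-S]{H-P-S} Hall, C.; Puder, D.; Sawin, W. F.; Ramanujan coverings of graphs. Adv. Math. 323 (2018), 367--410.

\bibitem[H-P]{H-P} Hatcher, L.; Petri, B.; Spectral gaps of double covers of hyperbolic surfaces. arXiv:2610.07193 (2026).

\bibitem[H-M-T]{H-M-T} Hide, W.; Macera, D.; Thomas, J.; Spectral gap with polynomial rate for random covering surfaces. Preprint (2025).

\bibitem[H-M]{H-M} Hide, W.; Magee, M.; Near optimal spectral gaps for hyperbolic surfaces. Ann. of Math. 198 (2023), 791--824.

\bibitem[K]{K} Kanai, M.; Analytic inequalities, and rough isometries between non-compact Riemannian manifolds. Lecture Notes in Math. 1201, Springer, 1986, 122--137.

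\bibitem[M-N-P]{M-N-P} Magee, M.; Naud, F.; Puder, D.; A random cover of a compact hyperbolic surface has relative spectral gap $\frac3{16}-\varepsilon$. Geom. Funct. Anal. 32 (2022), 595--661.

\bibitem[M-P-vH]{M-P-vH} Magee, M.; Puder, D.; van Handel, R.; Strong convergence of uniformly random permutation representations of surface groups. Preprint (2025).

\bibitem[M-S-S]{M-S-S} Marcus, A. W.; Spielman, D. A.; Srivastava, N.; Interlacing families I: Bipartite Ramanujan graphs of all degrees. Ann. of Math. 182 (2015), 307--325.

\bibitem[M-T]{M-T} Monk, L.; Thomas, J.; The tangle-free hypothesis on random hyperbolic surfaces. Int. Math. Res. Not. 2022, no. 22, 18154--18185.

\bibitem[O-R]{O-R} Otal, J.-P.; Rosas, E.; Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$. Duke Math. J. 150 (2009), 101--115.

\bibitem[P]{P} Pinsker, M. S.; On the complexity of a concentrator. 7th International Teletraffic Congress (1973), 318/1--318/4.

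\bibitem[R]{R} Rado, R.; A theorem on independence relations. Quart. J. Math. Oxford 13 (1942), 83--89.

\bibitem[St]{St} Stanley, R. P.; Two enumerative results on cycles of permutations. European J. Combin. 32 (2011), 937--943.

\end{thebibliography}
\end{document}
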